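\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}
\title[Euler characteristic and Lipschitz-Killing curvatures]{Euler characteristic and Lipschitz-Killing curvatures of open manifolds of nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Euler characteristic of a complete open manifold is the sum of its Lipschitz-Killing densities at infinity if the curvature operator is nonnegative, or if the sectional curvature is nonnegative and the dimension is at most six. In dimension six, where the Gauss-Bonnet integrand has no sign, we prove that it is integrable whenever the volume growth is Euclidean.
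\end{abstract}

\maketitle

\section{Introduction}

In [Du], Dutertre recovered the Euler characteristic of a closed semi-algebraic set $X\subset\mathbb{R}^n$ from the growth of its Lipschitz-Killing measures:
$$\chi(X)=\Lambda_0(X,X)+\sum_{k=1}^n\lim_{t\to+\infty}\frac{\Lambda_k(X,X\cap B_t)}{b_kt^k}.$$
For smooth $X$ these measures depend only on the metric, and for complete surfaces the formula goes back to Cohn-Vossen, Hartman and Shiohama [Co, Ha, Sh]. Dutertre asked for larger classes of manifolds on which it holds.

The classical setting for such questions is that of complete open manifolds of nonnegative sectional curvature [CG, Po, Wa, Ya]. Their curvature need not decay, and their cone at infinity may be singular or of lower dimension. We prove the intrinsic form of the formula in this setting. The following notations are used throughout:
\begin{itemize}
\item $M$ is a complete connected noncompact Riemannian manifold of dimension $n\ge2$ and of nonnegative sectional curvature,
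\item $r$ is the distance from a point $p\in M$, and $B_t=\{r\le t\}$,
\item $b_k$ and $s_k$ are the volumes of the unit $k$-ball and of the unit $k$-sphere,
\item $\Lambda_k=\lambda_k\,d\mathrm{vol}$ is the $k$-th Lipschitz-Killing measure of $M$, so that $\lambda_n=1$, $\lambda_{n-2}=\mathrm{Scal}/4\pi$ and $\lambda_0$ is the Gauss-Bonnet integrand,
\item $\vartheta=\lim_{t\to+\infty}\mathrm{vol}(B_t)/b_nt^n$ is the asymptotic volume ratio.
\end{itemize}
Assume that $n\le6$, or that the curvature operator is nonnegative. We show (Theorems 3.6 and 3.7) that all the limits below exist and that:
\begin{equation}\label{main}
\chi(M)=\Lambda_0(M)+\sum_{k=1}^n\lim_{t\to+\infty}\frac{\Lambda_k(B_t)}{b_kt^k},
\end{equation}
where
$$\Lambda_0(M)=\lim_{T\to+\infty}\frac1T\int_0^T\Lambda_0(B_t)\,dt.$$
No assumption is made on the volume. The average in $t$ is needed only when $n=6$, where nonnegative sectional curvature does not force $\lambda_0\ge0$ [Ge]. In that dimension we prove (Theorem 4.3) that if $\vartheta>0$ then:
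\begin{equation}\label{abs}
\int_M|\lambda_0|\le\frac{C}{\vartheta},
\end{equation}
with a universal constant $C$. So the total curvature of such a manifold exists in the usual sense, and \eqref{main} computes its Cohn-Vossen defect.

The closest earlier work is that of Xu [Xu]. Petrunin [Pe] had bounded $t^{2-n}\Lambda_{n-2}(B_t)$, and Xu proved that this quantity converges. He also obtained \eqref{main} for $n=3$, and the sharp inequality
\begin{equation}\label{yau}
\lim_{t\to+\infty}t^{2-n}\int_{B_t}\mathrm{Scal}\le4\pi b_{n-2}\,(\chi(M)-\vartheta)
\end{equation}
for $3\le n\le6$ and for manifolds with a pole. Hu and Zhang [HZ] treated convex Euclidean hypersurfaces by means of conic intrinsic volumes. Ge, Li and Li [GLL] used the Gauss-Bonnet formula on smoothly conical Ricci expanders. Formula \eqref{main} gives \eqref{yau} in every dimension when the curvature operator is nonnegative, together with its exact deficit and its analogues for all the $\Lambda_k$ (Corollary 3.8).

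Two questions remain open here. We do not prove \eqref{main} for $n\ge7$ under the sectional curvature assumption alone. We also do not prove that $\lambda_0$ is integrable when $n=6$ and $\vartheta=0$.

Section 2 introduces the curvatures and the integration by parts formula used in all the proofs. Section 3 establishes \eqref{main}, working first on the level sets of a convex function and then on large annuli. Section 4 is devoted to dimension six.

\section{Lipschitz-Killing curvatures of Riemannian manifolds}

We use double forms. Take two copies $\theta^1,\ldots,\theta^n$ and $e_1,\ldots,e_n$ of a local orthonormal coframe, and form the exterior algebra on these $2n$ anticommuting generators. Ordinary differential forms are written with the $\theta^i$. An element has type $(a,b)$ if it has degree $a$ in the $\theta^i$ and degree $b$ in the $e_i$. Elements of type $(a,a)$ are central. A bilinear form $A$, the curvature tensor and a vector field $X$ define the elements:
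$$A=\sum A_{ij}\theta^ie_j,\qquad R=\sum_{i<j,\,k<l}R_{ijkl}\,\theta^ie_k\theta^je_l,$$
$$X^\flat=\sum X_i\theta^i,\qquad \hat X=\sum X_ie_i,$$
where $R_{ijij}$ is a sectional curvature. We write $\omega^{(k)}=\omega^k/k!$, with $\omega^{(k)}=0$ for $k<0$. We denote by $[\omega]$ the coefficient of $\theta^1e_1\cdots\theta^ne_n$ in $\omega$, so that $[A^{(n)}]=\det A$. The Lipschitz-Killing curvatures are:
$$\lambda_{n-2j}=(2\pi)^{-j}[R^{(j)}g^{(n-2j)}],\qquad\lambda_k=0\ \hbox{ if $n-k$ is odd}.$$

Let $\Sigma$ be a hypersurface with unit normal $\nu$ and second fundamental form $A=\nabla\nu$. Its curvature is $R_\Sigma=R+A^2/2$. If $\Pi=\nu^\flat\hat\nu$, then $\Pi^2=0$, and $[\Pi\omega]$ equals the bracket $[\omega]_\Sigma$ of the restriction of $\omega$ to $\Sigma$. For a compact smooth domain $\Omega$ with outward normal $\nu$, Chern's formula [Ch1] reads:
\begin{equation}\label{chern}
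\chi(\Omega)=\Lambda_0(\Omega)+\sum_{2j\le n-1}\frac{1}{(2\pi)^js_{n-2j-1}}\int_{\partial\Omega}[R^{(j)}A^{(n-2j-1)}]_{\partial\Omega}.
\end{equation}
For a smooth family of metrics on a closed manifold of dimension $2j+l$, we have the first variation formula (see [La]):
\begin{equation}\label{var}
\frac{d}{dt}\int[R^{(j)}g^{(l)}]=\frac12\int[R^{(j)}g^{(l-1)}\dot g].
\end{equation}

We write $R^j\ge0$ if the restriction of $R^j$ to every tangent $2j$-plane has nonnegative bracket. Nonnegative sectional curvature implies $R^j\ge0$ for $j\le2$, by Milnor's theorem [Ch2]. A nonnegative curvature operator implies $R^j\ge0$ for all $j$: in that case $R$ is a sum of tensor squares of $2$-forms, so $R^j$ is a sum of tensor squares of $2j$-forms.

\begin{lemma}
Assume that $R^j\ge0$. If $A_i,B_i$ are symmetric bilinear forms with $-A_i\le B_i\le A_i$, then:
$$\big|[R^jB_1\cdots B_{n-2j}]\big|\le[R^jA_1\cdots A_{n-2j}].$$
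One of the $B_i$ may be nonsymmetric, provided that its symmetric part satisfies the inequality.
\end{lemma}

{\it Proof.} If $A_i=\alpha_i\otimes\alpha_i$, the right-hand side is $|\alpha_1\wedge\cdots\wedge\alpha_{n-2j}|^2$ times the bracket of $R^j$ on the common kernel of the $\alpha_i$. Hence it is nonnegative for all $A_i\ge0$. Now write $A_i=A_i^++A_i^-$ and $B_i=A_i^+-A_i^-$ with $A_i^\pm\ge0$, and expand. For the last claim, the automorphism $\theta^i\mapsto e_i$, $e_i\mapsto-\theta^i$ transposes bilinear forms and preserves $R$ and the bracket. $\hfill\Box$

The next identity comes from the Thom form of Mathai and Quillen [MQ]. Let $\nabla$ be the exterior covariant derivative. It is an odd derivation with $\nabla g=\nabla R=0$. Given a vector field $X$, let $\iota$ be the odd derivation with $\iota e_i=X_i$ and $\iota\theta^i=0$. Note that $\iota g=-X^\flat$.

\begin{lemma}
Let $X,Y$ be vector fields, and put $H=\nabla\hat X$ and $W=\nabla\hat Y$. Let $\Theta$ have type $(l,l)$, and let $\varphi,\psi$ be smooth functions, $\varphi$ having compact support. Set:
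$$P_k=\sum_{i\ge0}\big(\psi-\tfrac12|X|^2\big)^{(i)}H^{(k-2i)}.$$
Then for every $k\ge0$:
\begin{multline}\label{ibp}
\int\big[(\varphi W+d\varphi\,\hat Y)\Theta P_ke^R\big]\\
=\int\varphi\Big[\Big(\hat Y(\nabla\Theta)P_k+\big(\langle X,Y\rangle\Theta-\hat Y\iota\Theta\big)P_{k-1}-d\psi\,\hat Y\Theta P_{k-2}\Big)e^R\Big].
\end{multline}
\end{lemma}

{\it Proof.} Put $s=|X|^2/2$. We have $\iota H=-ds$, and the Ricci identity gives $\nabla H=\iota R$. Therefore, for every real $z$, the derivation $\nabla-z\iota$ annihilates $\exp(zH+R-z^2s)$. For every compactly supported $\omega$ we have $[\iota\omega]=0$ for degree reasons, and $\int[\nabla\omega]=0$ by Stokes' theorem. Hence:
$$\int\Big[(\nabla-z\iota)\big(\varphi e^{z^2\psi}\hat Y\Theta\big)\cdot\exp(zH+R-z^2s)\Big]=0.$$
Since $\exp(zH+z^2(\psi-s))=\sum P_kz^k$, the coefficient of $z^k$ gives \eqref{ibp}. $\hfill\Box$

When $\Theta=g^{(l)}$, the factor of $P_{k-1}$ in \eqref{ibp} is $\langle X,Y\rangle g^{(l)}-X^\flat\hat Yg^{(l-1)}$. The errors caused by smoothing will be controlled by a crude local bound.

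\begin{lemma}
Let $K\subset M$ be compact. If $f$ is smooth, with $|\nabla f|\le c$ and $\Hess f+cg\ge0$ on a fixed neighbourhood of $K$, then $\int_K\det(\Hess f+cg)$ is bounded independently of $f$.
\end{lemma}

{\it Proof.} In a coordinate ball, $\Hess f+cg$ is at most the Euclidean Hessian of $f+c'|x|^2$, where $c'$ does not depend on $f$. We may take this function strictly convex. Its gradient map is then injective and bounded, and the change of variables formula concludes. $\hfill\Box$

\section{Gauss-Bonnet formulas for open manifolds}

In this section we fix an integer $J\ge0$ and assume that:
\begin{equation}\label{hyp}
2J\le n-1\quad\hbox{and}\quad R^j\ge0\ \hbox{ for all }j\le J.
\end{equation}
Two ideas below appear in [Xu], for the scalar curvature and for the quadratic curvature in low dimension. The first is to test the Hessian comparison theorem on the level sets of a convex exhaustion. The second is to interpolate between the squares of that exhaustion and of $r$. Lemma 2.2 allows us to treat all orders.

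\subsection{The level sets}

Let $\beta$ be the supremum of the Busemann functions $\lim_{t\to+\infty}(t-d(\cdot,\gamma(t)))$ of the rays $\gamma$ from $p$. It is convex and $1$-Lipschitz [CG], and $\beta(p)=0$. Long minimal geodesics from $p$ make a small angle with some ray, so Toponogov's theorem gives $\beta/r\to1$ at infinity. We also have $\Hess(r^2/2)\le g$ in the weak sense.

By the approximation theorem of Greene and Wu [GW, Proposition 2.3], a function whose Hessian is weakly bounded below by a constant can be approximated in the fine $C^0$ topology by smooth functions. The loss in the Hessian bound can be any prescribed positive continuous function.

\begin{lemma}
Let $0<\varepsilon\le e^{-r}$ be continuous. There are smooth functions $\rho$ and $U$ on $M$, with gradients locally bounded independently of $\varepsilon$, such that:
\begin{enumerate}
\item $B:=\Hess\rho+\varepsilon g\ge0$, $\ D:=(1+\varepsilon)g-\Hess U\ge0$ and $|U-r^2/2|\le\varepsilon$,
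\item $\langle\nabla U,\nabla\rho\rangle\ge\rho$,
\item at infinity, $\rho/r\to1$, $|\nabla\rho-\gamma'|\to0$ and $|\nabla U/r-\gamma'|\to0$, where $\gamma'$ is the final velocity of any unit speed minimal geodesic from $p$.
\end{enumerate}
\end{lemma}

{\it Proof.} Choose $\rho$ with $|\rho+3-\beta|\le\varepsilon$ and $B\ge0$. Then choose $U$ as in (1). A one-sided Hessian bound and closeness to a Lipschitz function bound the gradient. In particular $|\nabla\rho|\le1+o(1)$ at infinity and $|\nabla U|\le r+O(1)$.

Along a minimal geodesic $\gamma$ from $p$ to $x$ we have:
$$r\langle\nabla\rho,\gamma'\rangle=\rho(x)-\rho(p)+\int_0^r\tau(\rho\circ\gamma)''\,d\tau\ge\rho(x)+1.$$
By the first variation of length, $r^2/2$ increases at rate at least $\rho+1$ along the integral curves of $\nabla\rho$. On these curves the second derivative of $U$ is locally bounded above, independently of $U$. So (2) holds once $U$ is close enough to $r^2/2$ in the fine topology. Finally (3) follows from the displayed inequality, from (2) and from the gradient bounds. $\hfill\Box$

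By Lemma 2.3 applied to $\rho-U$, the integral of $\det(g+B+D)$ on each compact set is bounded independently of $\varepsilon$. We can therefore fix $\varepsilon$ so small that:
\begin{equation}\label{eps}
\int_M\varepsilon\,(1+r)(1+|R|)^n\det(g+B+D)<+\infty.
\end{equation}
For $t$ larger than some $t_0\ge1$, the set $\Sigma_t=\{\rho=t\}$ is a closed hypersurface with unit normal $\nu=\nabla\rho/|\nabla\rho|$ and second fundamental form $A=\Hess\rho/|\nabla\rho|$. For $j\le J$ we set:
$$Z_j(t)=\int_{\Sigma_t}[R_\Sigma^{(j)}g^{(n-1-2j)}]_\Sigma.$$

\begin{proposition}
Let $j\le J$ and $l=n-1-2j$.
\begin{enumerate}
\item The function $t^{-l}Z_j(t)$ has a finite limit $z_j$ at infinity.
\item If $l\ge1$, then $\int_{t_0}^{+\infty}t^{-l-1}\int_{\Sigma_t}[R^jDg^{l-1}]_\Sigma\,dt<+\infty$.
\item If $2i+k\le2J$, then $\int_T^{2T}\int_{\Sigma_t}\big|[R^iA^kg^{n-1-2i-k}]_\Sigma\big|\,dt=O(T^{n-2i-k})$.
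\end{enumerate}
\end{proposition}

{\it Proof.} We write $\simeq$ for equality up to an integrable function of $t$. Put $A_+=B/|\nabla\rho|$ and $R_+=R+A_+^2/2$. By \eqref{eps} and the coarea formula, replacing $A$ by $A_+$ in the integrals below changes them by integrable functions. The form $R_+^j$ is a combination of the $R^iA_+^{2j-2i}$ with positive coefficients, so Lemma 2.1 applies to it. In particular:
\begin{equation}\label{Z}
Z_j\simeq\int_{\Sigma_t}[R_+^{(j)}g^{(l)}]_\Sigma\ge0.
\end{equation}
If $l=0$, then $Z_j$ is constant by \eqref{var}.

Assume $l\ge1$. Put $G=R_+^{(j)}g^{(l-1)}$ and $h=\langle\nabla U,\nu\rangle$. By Lemma 3.1, $h\ge t/|\nabla\rho|$. The intrinsic Hessian of $U$ on $\Sigma_t$ is $(1+\varepsilon)g-D-hA$. Its product with $R_\Sigma^{(j)}g^{(l-1)}$ has integral zero by Stokes' theorem. Hence:
\begin{equation}\label{mink}
lZ_j\simeq\int_{\Sigma_t}[G(D+hA_+)]_\Sigma.
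\end{equation}
Along the flow of $\nabla\rho/|\nabla\rho|^2$, the induced metric has derivative $2A/|\nabla\rho|$. So \eqref{var} gives:
$$lZ_j-tZ_j'\simeq\int_{\Sigma_t}\Big[G\Big(D+\big(h-\tfrac{t}{|\nabla\rho|}\big)A_+\Big)\Big]_\Sigma\ge\int_{\Sigma_t}[R^{(j)}Dg^{(l-1)}]_\Sigma\ge0.$$
The left-hand side is $-t^{l+1}(t^{-l}Z_j)'$. Thus $t^{-l}Z_j$ has a limit in $[-\infty,+\infty)$, and this limit is nonnegative by \eqref{Z}. This proves (1), and integrating the last inequality proves (2). Assertion (3) follows from (1) and \eqref{Z} when $k$ is even, and from (1) and \eqref{mink} when $k$ is odd. $\hfill\Box$

\subsection{The large annuli}

We now replace $g,\rho,U$ by $T^{-2}g$, $T^{-1}\rho$, $T^{-2}U$, keeping the same letters, and let $T\to+\infty$. Below, $\varphi=\varphi(\rho)$ is an arbitrary fixed nonnegative smooth function of $\rho$ with compact support in $(0,+\infty)$. Pointwise estimates are uniform on its support. We set:
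$$\Pi=\nu^\flat\hat\nu,\quad Q=g-\Pi,\quad w=\tfrac12\rho^2-U,\quad W=\Hess w,\quad E=W+3g.$$
By Lemma 3.1 we have $|\nabla\rho|\to1$, $|\nabla w|\to0$ and $\Hess\rho\ge-o(1)g$. Since
$$W=d\rho\otimes d\rho+\rho\Hess\rho+D-(1+\varepsilon)g,$$
we get:
\begin{equation}\label{DW}
0\le D\le W+Q+o(1)g.
\end{equation}
For large $T$ it follows that $E\ge g+D$. Thus $W$, $D$, $\Hess U$ and $\Hess\rho$ lie between two fixed multiples of $E$. Note also that $g^{(l)}=Q^{(l)}+\Pi g^{(l-1)}$.

We begin with an estimate of Chern-Levine-Nirenberg type.

\begin{lemma}
If $2j+k\le2J+1$, then $\int\varphi[R^jE^kg^{n-2j-k}]=O(1)$.
\end{lemma}

{\it Proof.} First let $k=0$, and put $l=n-2j$ and $N=\nabla\hat\nu$. We apply \eqref{ibp} with $X=Y=\nu$, $\psi=1/2$ and $\Theta=g^{(l)}$. For $-1\le i<j$ and $m=2j-2i$, we obtain:
\begin{multline*}
\int\varphi\big[(g^{(l)}-\Pi g^{(l-1)})N^{(m-2)}R^{(i+1)}\big]\\
=m\int\varphi[g^{(l)}N^{(m)}R^{(i)}]+\int\varphi'|\nabla\rho|\,[\Pi g^{(l)}N^{(m-1)}R^{(i)}].
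\end{multline*}
The restriction of $N$ to $\Sigma_t$ is $A$, so the terms containing $\Pi$ are bounded by Proposition 3.2 (3). The right-hand side vanishes for $i=-1$. Increasing $i$ step by step, we find that $\int\varphi[g^{(l)}R^{(j)}]$ is bounded.

We continue by induction on $k$, for all $j$ and $\varphi$ at once. Apply \eqref{ibp} with index $k-1$, taking $X=Y=\nabla w$, $\psi=0$ and $\Theta=g^{n-2j-k}$. One term is a positive multiple of $\int\varphi[R^jW^k\Theta]$. By Lemma 2.1, every other integrand is bounded by a constant times a bracket $[R^iE^mg^{n-2i-m}]$ with $m<k$ and $2i+m\le2j+k$. The same is true of the terms in the expansion of $[R^j(E^k-W^k)\Theta]$. The induction hypothesis applies to all of them. $\hfill\Box$

\begin{lemma}
Let $a\ge1$, $b\ge0$ and $a+b+2j\le2J+1$. Put $l=n-a-b-2j$, and let $\Theta$ be $g^l$ or, if $l\ge1$, $\Pi g^{l-1}$. Then $\int\varphi[W^aD^bR^j\Theta]\to0$.
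\end{lemma}

{\it Proof.} By Lemma 3.3 we may replace $\Pi$ by $d\rho\otimes d\rho$. Then $\nabla\Theta$ is either $0$ or $-d\rho\,(\Hess\rho)\,g^{l-1}$. Fix $\tau\in[0,1]$ and apply \eqref{ibp} with:
$$X=\nabla(U+\tau w),\qquad Y=\nabla w,\qquad\psi=U,\qquad k=a+b-1.$$
Both $|Y|$ and $\psi-|X|^2/2$ tend to $0$. Every term other than the one containing $W(\Hess U+\tau W)^kR^j\Theta$ carries one of these small factors. By Lemma 2.1 it is bounded by $o(1)[R^iE^mg^{n-2i-m}]$, with $2i+m\le2J+1$. Lemma 3.3 then gives:
$$\int\varphi[W(\Hess U+\tau W)^kR^j\Theta]\to0.$$
This is a polynomial in $\tau$ of bounded degree, so each of its coefficients tends to $0$. This proves the lemma with $\Hess U$ in place of $D$. It remains to expand the powers of $D=(1+\varepsilon)g-\Hess U$. $\hfill\Box$

On a cone, $D$ vanishes and so does the curvature in the radial direction. The next proposition says that both facts hold asymptotically on $M$, even when $\vartheta=0$.

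\begin{proposition}
For every $j\le J$:
\begin{enumerate}
\item[$(a_j)$] $\int\varphi[R^jQ^{n-2j}]\to0$,
\item[$(b_j)$] $\int\varphi[R^jD^kg^{n-2j-k}]\to0$ if $k\ge1$ and $2j+k\le\min(2J+1,n-1)$.
\end{enumerate}
\end{proposition}

{\it Proof.} Assertion $(a_0)$ holds because $Q$ has rank $n-1$.

Assume $(a_j)$. If $l=n-1-2j$ is zero, $(b_j)$ is empty. Otherwise write $g^l=Q^l+l\Pi g^{l-1}$. The convergence in Proposition 3.2 (2) gives $\int\varphi[R^jD\Pi g^{l-1}]\to0$. By \eqref{DW}:
$$0\le\int\varphi[R^jDQ^l]\le\int\varphi[R^jWQ^l]+\int\varphi[R^jQ^{l+1}]+o(1).$$
The right-hand side tends to $0$ by Lemma 3.4 and $(a_j)$. This proves $(b_j)$ for $k=1$. For larger $k$, \eqref{DW} and $Q\le g$ give:
$$\int\varphi[R^jD^kg^{n-2j-k}]\le\int\varphi[R^jD^{k-1}(W+g)g^{n-2j-k}]+o(1),$$
and we conclude by Lemma 3.4 and induction on $k$.

Now assume $(b_j)$, with $j<J$, and put $l=n-2j-2$. Take $X=Y=\nabla U$ and $H=\Hess U$. We write \eqref{ibp} for $k=1$ and $\Theta=g^{(l)}$, and subtract \eqref{ibp} for $k=0$ and $\Theta=g\cdot g^{(l)}$. This gives:
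\begin{multline*}
\int\big[(\varphi H+d\varphi\,\hat X)(H-g)R^{(j)}g^{(l)}\big]\\
=\int\varphi\big[(|X|^2g^{(l)}-X^\flat\hat Xg^{(l-1)})R^{(j+1)}\big].
\end{multline*}
Since $H-g=\varepsilon g-D$, the left-hand side tends to $0$ by $(b_j)$ for $k=1,2$. Since $X=\rho\nu+o(1)$, the right-hand side is $\int\varphi\rho^2[Q^{(l)}R^{(j+1)}]+o(1)$. This proves $(a_{j+1})$. $\hfill\Box$

\begin{theorem}
Assume \eqref{hyp}. For $k=n-2j$ with $j\le J$, the limit
$$v_k=\lim_{t\to+\infty}\frac{\Lambda_k(B_t)}{b_kt^k}$$
exists. It is finite, nonnegative and independent of $p$.
\end{theorem}

{\it Proof.} Put $l=n-1-2j$. In the rescaled metric, Proposition 3.2 (1) and the coarea formula give:
$$\int\varphi|\nabla\rho|\,\big[\Pi(R+A^2/2)^{(j)}g^{(l)}\big]\to z_j\int_0^{+\infty}\varphi(t)t^l\,dt.$$
On the level sets of $\rho$ we have $\rho|\nabla\rho|A=(1+\varepsilon)g-D+W$. By Lemma 3.3 we may replace $|\nabla\rho|$ by $1$ and $\varepsilon$ by $0$. After expansion, the terms containing $W$ tend to $0$ by Lemma 3.4. The remaining terms containing $D$ tend to $0$ by the assertions $(b_i)$. So $A$ may be replaced by $g/\rho$. By $(a_i)$, the bracket $[\Pi R^{(i)}g^{(n-1-2i)}]$ may then be replaced by $(2\pi)^i\lambda_{n-2i}$. We arrive at:
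$$\sum_{i=0}^jc_{ij}\int\varphi\,\rho^{2i-2j}\lambda_{n-2i}\to z_j\int_0^{+\infty}\varphi(t)t^l\,dt,$$
where the $c_{ij}$ are constants and $c_{jj}>0$. By induction on $j$, there are numbers $v_k$ such that, for every $\varphi$:
\begin{equation}\label{weak}
\int\varphi\lambda_k\to v_k\,s_{k-1}\int_0^{+\infty}\varphi(t)t^{k-1}dt.
\end{equation}
We know that $\lambda_k\ge0$, that $\rho/r\to1$ and that $s_{k-1}=kb_k$. In the original metric, it follows that $T^{-k}\Lambda_k(B_{2T}\setminus B_T)\to(2^k-1)b_kv_k$. Since $k\ge1$, summing over dyadic annuli gives the stated limit. Independence of $p$ follows from $\lambda_k\ge0$. $\hfill\Box$

In particular $v_{n-4}$ exists for every $M$ of dimension $n\ge5$. We put $v_k=0$ when $n-k$ is odd.

\begin{theorem}
Assume that $R^j\ge0$ whenever $2j<n$. This is the case if $n\le6$ or if the curvature operator is nonnegative. Then:
$$\lim_{T\to+\infty}\frac1T\int_0^T\Lambda_0(B_t)\,dt=\chi(M)-\sum_{k=1}^nv_k.$$
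\end{theorem}

{\it Proof.} We take $J=\lfloor(n-1)/2\rfloor$ and work in the rescaled metric. Let $K_t=\{U\le t^2/2\}$, for $1\le t\le2$. For large $T$, the proper function $U$ has no critical point outside the interior of $K_1$, so $\chi(K_t)=\chi(M)$. The unit normal of $\partial K_t$ is $\nu+o(1)$. Its second fundamental form is $((1+\varepsilon)g-D)/|\nabla U|$, where $|\nabla U|=t+o(1)$.

We apply \eqref{chern} to $K_t$ and integrate over $t\in[1,2]$. Lemma 3.3 bounds the integrals of the absolute values of all the boundary terms. We record that:
\begin{equation}\label{L1}
\int_1^2|\Lambda_0(K_t)|\,dt=O(1).
\end{equation}
The terms containing $D$ tend to $0$ by $(b_j)$. Put $k=n-2j$. By $(a_j)$, the $j$-th boundary term contributes:
$$\int_{K_2\setminus K_1}\frac{\lambda_k}{s_{k-1}\rho^{k-1}}+o(1),$$
which tends to $v_k$ by \eqref{weak}. Thus $\int_1^2\Lambda_0(K_t)\,dt\to\chi(M)-\sum v_k$.

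We return to the original metric. By \eqref{eps}, the function $|\sqrt{2U}-r|\,|\lambda_0|$ is integrable near infinity, so we may replace the sublevel sets of $U$ by balls. Hence $\frac1T\int_T^{2T}\Lambda_0(B_t)\,dt$ has the same limit. Summing over dyadic intervals ends the proof. $\hfill\Box$

\begin{corollary}
Assume that $n\le5$ or that the curvature operator is nonnegative. Then $\lambda_0$ is integrable and:
$$\chi(M)=\int_M\lambda_0+v_1+\cdots+v_n,$$
where every term is nonnegative and $v_n=\vartheta$. In particular $v_k\le\chi(M)-\vartheta$ for $1\le k<n$, and \eqref{yau} holds if $n\ge3$.
\end{corollary}

{\it Proof.} Here $\lambda_0\ge0$, so $\Lambda_0(B_t)$ is nondecreasing and has the same limit as its averages. $\hfill\Box$

Equality $v_k=\chi(M)-\vartheta$ holds for $S^{2j}\times\mathbb{R}^k$, so these bounds are sharp when $n-k$ is even.

\section{Application to the six-dimensional case}

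We recall what is known about total curvature. Cohn-Vossen [Co] showed that $\lambda_0$ is integrable when $n=2$, with integral at most $\chi(M)$. Poor [Po] and Walter [Wa] extended this to $n=4$. The argument has two parts: the boundary terms in \eqref{chern} are nonnegative for convex domains, and $\lambda_0\ge0$. In dimension six the first part survives. The second fails, since Geroch [Ge] found a curvature tensor with positive sectional curvatures and $\lambda_0<0$. So the difficulty is to bound the negative part of $\lambda_0$.

In this section $n=6$ and $\vartheta>0$. Then $M$ is diffeomorphic to $\mathbb{R}^6$ (see [MT]), and $\chi(M)=1$. We put:
$$\kappa=[R^{(3)}]=(2\pi)^3\lambda_0,\qquad S(\Omega)=\int_\Omega|\kappa|.$$
For $X=Y=\nabla f$, $H=\Hess f$, $\Theta=1$ and $k=1$, formula \eqref{ibp} becomes:
\begin{equation}\label{six}
\int\varphi[R^{(2)}H^2]=\int\varphi|\nabla f|^2\kappa-\int[d\varphi\,\hat XHR^{(2)}].
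\end{equation}
A divergence identity of this kind also underlies the proof of \eqref{yau} for $n=6$ in [Xu]. We choose $f$ by optimal transport, so that the left-hand side controls $|\kappa|$. This step is modelled on Serre's proof of compensated integrability [Se]. The target of the transport is a thin distant annulus. Then $|\nabla f|$ is almost constant, and the right-hand side sees little more than the signed integral of $\kappa$.

\begin{lemma}
There is a constant $c_0>0$ with the following property. If $R$ is a curvature tensor on $\mathbb{R}^6$ with nonnegative sectional curvatures and $A\ge0$ is a symmetric bilinear form, then:
$$[R^{(2)}A^2]\ge c_0\,\big|[R^{(3)}]\big|^{2/3}(\det A)^{1/3}.$$
\end{lemma}

{\it Proof.} By continuity we may assume $A>0$. A change of scalar product multiplies both sides by the same factor and preserves the hypothesis on $R$. So we may assume $A=g$. Put $q=[R^{(2)}g^{(2)}]$. We must show that $|[R^{(3)}]|\le Cq^{3/2}$.

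Write $K_{ab}=R_{abab}$. In an orthonormal basis, $q$ is the sum of the nonnegative brackets $q_{abcd}$ of $R^{(2)}$ on the coordinate $4$-planes. Expanding gives:
\begin{multline*}
q_{1234}=K_{12}K_{34}+K_{13}K_{24}+K_{14}K_{23}\\
+R_{1234}^2+R_{1324}^2+R_{1423}^2-2\sum_{\{b,c\}}R_{abac}R_{dbdc},
\end{multline*}
where $\{b,c\}$ runs over the six pairs and $\{a,d\}$ is the complementary pair.

Let the first two basis vectors span a plane of maximal sectional curvature, and let $i,j$ range over $\{3,\ldots,6\}$. Maximality gives $R_{121i}=R_{212i}=0$. Rotating the first two vectors, we arrange that $\sum_iR_{i1i2}=0$. Rotating the last four, we arrange that $R_{1i1j}=0$ for $i\ne j$. The cross terms that remain in $\sum_{i<j}q_{12ij}$ add up to
$$-2\sum_{i<j}R_{i1i2}R_{j1j2}=\sum_iR_{i1i2}^2\ge0.$$
Therefore:
$$q\ge K_{12}\sum_{i<j}K_{ij}+\sum_{i\ne j}K_{1i}K_{2j}.$$
Since $K_{12}$ is maximal, $K_{ab}K_{cd}\le q$ whenever $a,b,c,d$ are distinct.

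A permutation $\sigma$ of $\{1,\ldots,6\}$ without fixed points has cycle type $(2,2,2)$, $(2,4)$, $(3,3)$ or $(6)$. In each case the six pairs $\{a,\sigma(a)\}$ can be grouped into three couples of disjoint pairs. Since $K_{aa}=0$, we get $\prod_aK_{a\sigma(a)}\le q^3$ for every permutation $\sigma$.

Let $\eta>0$. We apply the duality theorem for the assignment problem [Ku] to the matrix $\log(K_{ab}+\eta)$. It provides positive numbers $x_a,y_a$ with:
$$K_{ab}+\eta\le x_ay_b,\qquad\prod_ax_ay_a=\max_\sigma\prod_a(K_{a\sigma(a)}+\eta).$$
Put $m_a=\sqrt{x_ay_a}$. By symmetry, $K_{ab}\le m_am_b$. Divide the $a$-th basis vector by $\sqrt{m_a}$, and declare the new basis orthonormal. The scalar curvature of $R$ is now at most $30$. As the sectional curvatures are nonnegative, all components of $R$ are universally bounded. Returning to the old basis, we obtain $|[R^{(3)}]|\le C\prod m_a$. We conclude by letting $\eta\to0$. $\hfill\Box$

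Fix $c_1\in(0,1]$ such that $c_0c_1^{-2/3}\ge8$.

\begin{lemma}
Let $\Omega\subset M$ be compact with $S(\Omega)\ge1$, and put $\tau=c_1(\vartheta/S(\Omega))^{1/2}\le1$. Let $\varphi\ge0$ be continuous on $\Omega$. If $t_1$ is large enough and $t_2>t_1$, there are numbers $\delta_i\to0$ and smooth functions $f_i$ on a fixed neighbourhood of $B_{t_2}$ such that, on this neighbourhood:
\begin{enumerate}
\item $f_i(p)=0$, $\ \Hess f_i+\delta_ig\ge0$, and $f_i\ge r/2$ outside $B_{t_1}$,
\item $\sup|\nabla f_i|\le1+\tau+o(1)$, and $\max(1-|\nabla f_i|,0)\to0$ in measure,
\item $\liminf\int_\Omega\varphi[R^{(2)}(\Hess f_i+\delta_ig)^2]\ge8\tau\int_\Omega\varphi|\kappa|$.
\end{enumerate}
\end{lemma}

{\it Proof.} Let $\mu$ be the probability density $|\kappa|/S(\Omega)$ on $\Omega$. Let $\mathcal{A}$ be the closure of $\{L<r<(1+\tau)L\}$. For large $L$ we have $\mathrm{vol}(\mathcal{A})\ge\vartheta\tau L^6$. We transport $\mu$ to the normalized volume of $\mathcal{A}$, with cost $d^2/2$.

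By [Mc] and [CMS, Theorem 4.2], the optimal map is $x\mapsto y=\exp_x\nabla\Psi(x)$, for a function of the form:
$$\Psi(x)=\max_{y\in\mathcal{A}}\big(a(y)-\tfrac12d(x,y)^2\big).$$
Moreover, at $\mu$-almost every $x$, the point $y$ is not in the cut locus of $x$, the form $\Hess\Psi+\Hess(d_y^2/2)$ is positive, and:
$$\mathrm{vol}(\mathcal{A})\,\mu(x)=\det(d\exp_x)\,\det\big(\Hess\Psi+\Hess(d_y^2/2)\big).$$
Here $d_y=d(\cdot,y)$, and $\Hess\Psi$ is the Hessian in the sense of Alexandrov. Nonnegative curvature gives $\det(d\exp_x)\le1$ and $\Hess(d_y^2/2)\le g$. It also gives $\Hess\Psi\ge-g$ weakly on $M$.

Put $f=(\Psi-\Psi(p))/L$. Then $\det(\Hess f+g/L)\ge\vartheta\tau\mu$ almost everywhere on $\Omega$. By Lemma 4.1 and the choice of $\tau$:
\begin{equation}\label{gain}
[R^{(2)}(\Hess f+g/L)^2]\ge c_0\Big(\frac{\vartheta\tau}{S(\Omega)}\Big)^{1/3}|\kappa|\ge8\tau|\kappa|
\end{equation}
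almost everywhere on $\Omega$. At every point $x$ where $f$ is differentiable, $|\nabla f|=d(x,y)/L$ for some $y\in\mathcal{A}$. So on a fixed ball, $1-O(1/L)\le|\nabla f|\le1+\tau+O(1/L)$ almost everywhere.

Next suppose that $\Omega\subset B_{r_0}$. If $r(x)$ is large, some ray $\gamma$ from $p$ makes an angle at most $\pi/6$ with a minimal geodesic to $x$. For $y=\gamma(L)$, Toponogov's theorem gives $d(x,y)^2\le L^2+r^2-\sqrt3Lr$. The optimal plan has compact support and projects onto $\mathcal{A}$, so $y$ realizes the maximum defining $\Psi(x')$ for some $x'\in\Omega$. Thus, on a fixed ball:
$$f(x)\ge f(x')+\frac{d(x',y)^2-d(x,y)^2}{2L}\ge\frac{\sqrt3}{2}r(x)-4r_0-O(1/L).$$
This exceeds $2r(x)/3$ outside $B_{t_1}$ if $t_1$, and then $L$, are large.

Finally we smooth $f$ by Riemannian convolution [GW]. As the radius of the kernel tends to $0$, the smoothed functions converge uniformly on the fixed ball. The lower Hessian bound and the Lipschitz bound are preserved up to $o(1)$. The first and second derivatives converge at every point where $f$ has a second order Taylor expansion, hence almost everywhere. We take $L=L_i\to+\infty$ and $\delta_i=2/L_i$, choose the radius small enough for each $i$, and normalize the value at $p$. Then (1) and (2) hold, and (3) follows from \eqref{gain} and Fatou's lemma. $\hfill\Box$

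\begin{theorem}
Let $M$ be a complete open six-dimensional manifold of nonnegative sectional curvature, with $\vartheta>0$. Then $\int_M|\lambda_0|\le C/\vartheta$, where $C$ is a universal constant, and:
$$\int_M\lambda_0=1-\vartheta-v_4-v_2\le1-\vartheta.$$
\end{theorem}

{\it Proof.} The formula follows from the estimate and from Theorems 3.6 and 3.7. We first prove that $S(M)$ is finite, and then bound it. In both steps, Lemma 2.3 shows that replacing $\Hess f_i$ by $\Hess f_i+\delta_ig$ changes the integrals by $o(1)$ as $i\to+\infty$.

{\it Finiteness.} We work in the metric $T^{-2}g$, with $T$ large and fixed. This changes neither $S$ nor $\vartheta$. The constants $C_1,C_2,\ldots$ may depend on $M$, but not on $T$. Let $K_t$ be the sets in the proof of Theorem 3.7. We will bound $S(K_1)$, so we may assume $S(K_1)\ge1$.

Let $1\le a<b\le2$. Let $\varphi$ be a nonincreasing function of $\sqrt{2U}$, equal to $1$ on $K_a$ and to $0$ outside $K_b$, with $|\varphi'|\le2/(b-a)$. By \eqref{L1}:
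$$\Big|\int\varphi\kappa\Big|\le\frac{C_1}{b-a}.$$
Take the functions $f_i$ of Lemma 4.2 for $\Omega=K_b$ and $t_2\ge4$, and put $X_i=\nabla f_i$ and $H_i=\Hess f_i$. By property (2):
$$\int\varphi|\nabla f_i|^2\kappa\le\frac{C_1}{b-a}+3\tau\int\varphi|\kappa|+o(1).$$
To estimate the last term of \eqref{six}, fix a cut-off function $\zeta(\rho)\ge0$, supported in $\{1/3\le\rho\le3\}$ and equal to $1$ on $K_2\setminus K_1$. Stokes' theorem gives $\int\zeta[H_igR^2]=-\int[d\zeta\,\hat X_igR^2]$. Hence, by Lemmas 2.1 and 3.3:
$$\Big|\int[d\varphi\,\hat X_iH_iR^{(2)}]\Big|\le\frac{C_2}{b-a}\int\zeta[(H_i+2g)gR^2]\le\frac{C_3}{b-a}.$$
We insert these bounds and property (3) in \eqref{six}. This yields:
$$5\tau\int\varphi|\kappa|\le\frac{C_1+C_3}{b-a}.$$
In view of the value of $\tau$, we obtain:
$$S(K_a)\le\frac{C_4}{b-a}\,S(K_b)^{1/2}.$$
We iterate this along the sequence $2-2^{-m}$, $m\ge0$. Since $S(K_2)$ is finite:
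$$S(K_1)\le\prod_{m\ge0}(2^{m+1}C_4)^{2^{-m}}.$$
The product converges and does not depend on $T$. The sets $K_1$ exhaust $M$ as $T\to+\infty$, so $S(M)<+\infty$.

{\it The universal bound.} We return to the original metric, and we may assume $S(M)\ge2$. Choose a ball $\Omega$ with $S(M)\le2S(\Omega)$. Apply Lemma 4.2 with the weight $1$ and with $t_2=12t_1$. We take $t_1$ so large that $\Omega\subset B_{t_1}$ and that $|\nabla U/r-\gamma'|<1/10$ outside $B_{t_1}$.

For $4t_1\le t\le5t_1$, put $\Omega_t=\{f_i\le t\}\cap B_{t_2}$. For large $i$ we have $|\nabla f_i|\le3$, so $B_{t_1}\subset\Omega_t\subset B_{10t_1}$. On $\partial\Omega_t$, property (1) gives $\langle\nabla f_i,\gamma'\rangle\ge1/2-o(1)$. Therefore $\langle\nabla f_i,\nabla U\rangle>0$ there. So $\Omega_t$ is a smooth domain containing all the zeros of $\nabla U$, and $\nabla U$ points outwards along its boundary. The Poincar\'e-Hopf theorem gives $\chi(\Omega_t)=\chi(M)=1$.

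Let $\phi$ be a smooth function decreasing from $1$ to $0$ on $[4t_1,5t_1]$, and constant on both sides of this interval. Put $\varphi=\phi(f_i)$ on $B_{t_2}$, and let $A$ be the second fundamental form of $\partial\Omega_t$. By the coarea formula, \eqref{six} reads:
$$\int\varphi[R^{(2)}H_i^2]=\int\varphi|\nabla f_i|^2\kappa+\int|\phi'(t)|\int_{\partial\Omega_t}|\nabla f_i|^2[R^{(2)}A]_{\partial\Omega_t}\,dt.$$
After integration in $t$, and up to $o(1)$, we may replace $A$ by the nonnegative form $(H_i+\delta_ig)/|\nabla f_i|$. All the boundary integrands in \eqref{chern} are then nonnegative. Discarding those with $j=0$ and $j=1$ gives:
$$\int\varphi\kappa+\int|\phi'(t)|\int_{\partial\Omega_t}[R^{(2)}A]_{\partial\Omega_t}\,dt\le(2\pi)^3+o(1).$$
We multiply this by $(1+\tau)^2\le4$ and compare it with the previous identity, using property (2). We find:
$$\int\varphi[R^{(2)}H_i^2]\le4(2\pi)^3+3\tau S(M)+o(1).$$
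Since $\varphi=1$ on $\Omega$, property (3) shows that the left-hand side is at least $8\tau S(\Omega)-o(1)$. Hence $\tau S(\Omega)\le2(2\pi)^3$. In other words $c_1^2\vartheta S(\Omega)\le4(2\pi)^6$, which proves the estimate. $\hfill\Box$

The restriction to dimension six in the inequalities is tied to Hopf's conjecture. Let $N$ be a closed six-dimensional manifold of nonnegative sectional curvature. Then $v_1=\chi(N)$ for $N\times\mathbb{R}$, and $\lambda_0=0$ on $N\times\mathbb{R}^2$. So the nonnegativity of the densities in dimension seven would imply $\chi(N)\ge0$, and so would the Cohn-Vossen inequality in dimension eight. This obstacle does not affect formula \eqref{main} itself. Extending that formula requires bounds for the curvatures $\lambda_{n-2j}$ with $j\ge3$, of the kind conjectured by Alesker [Al].

\begin{thebibliography}{CMS}
\bibitem[Al]{Al} S. Alesker, Some conjectures on intrinsic volumes of Riemannian manifolds and Alexandrov spaces, arXiv:1611.09546.
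\bibitem[CG]{CG} J. Cheeger and D. Gromoll, On the structure of complete manifolds of nonnegative curvature, Ann. of Math. 96 (1972).
\bibitem[Ch1]{Ch1} S.-S. Chern, On the curvatura integra in a Riemannian manifold, Ann. of Math. 46 (1945).
\bibitem[Ch2]{Ch2} S.-S. Chern, On curvature and characteristic classes of a Riemann manifold, Abh. Math. Sem. Univ. Hamburg 20 (1955).
\bibitem[Co]{Co} S. Cohn-Vossen, K\"urzeste Wege und Totalkr\"ummung auf Fl\"achen, Compositio Math. 2 (1935).
\bibitem[CMS]{CMS} D. Cordero-Erausquin, R. McCann and M. Schmuckenschl\"ager, A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb, Invent. Math. 146 (2001).
\bibitem[Du]{Du} N. Dutertre, Euler characteristic and Lipschitz-Killing curvatures of closed semi-algebraic sets, Geom. Dedicata 158 (2012).
\bibitem[GLL]{GLL} J. Ge, C. Li and R. Li, Total scalar curvature under a curvature operator lower bound, arXiv:2609.19851.
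\bibitem[Ge]{Ge} R. Geroch, Positive sectional curvatures does not imply positive Gauss-Bonnet integrand, Proc. Amer. Math. Soc. 54 (1976).
\bibitem[GW]{GW} R. Greene and H. Wu, $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem[Ha]{Ha} P. Hartman, Geodesic parallel coordinates in the large, Amer. J. Math. 86 (1964).
\bibitem[HZ]{HZ} Q. Hu and S. Zhang, Curvature integral on convex hypersurfaces, arXiv:2610.03490.
\bibitem[Ku]{Ku} H. Kuhn, The Hungarian method for the assignment problem, Naval Res. Logist. Quart. 2 (1955).
\bibitem[La]{La} M.-L. Labbi, Variational properties of the Gauss-Bonnet curvatures, Calc. Var. Partial Differential Equations 32 (2008).
\bibitem[MT]{MT} V. Marenich and V. Toponogov, Open manifolds of nonnegative curvature, Itogi Nauki i Tekhniki, Probl. Geom. 21 (1989).
\bibitem[MQ]{MQ} V. Mathai and D. Quillen, Superconnections, Thom classes, and equivariant differential forms, Topology 25 (1986).
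\bibitem[Mc]{Mc} R. McCann, Polar factorization of maps on Riemannian manifolds, Geom. Funct. Anal. 11 (2001).
\bibitem[Pe]{Pe} A. Petrunin, An upper bound for the curvature integral, St. Petersburg Math. J. 20 (2009).
\bibitem[Po]{Po} W. Poor, Some results on nonnegatively curved manifolds, J. Differential Geom. 9 (1974).
\bibitem[Se]{Se} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem[Sh]{Sh} K. Shiohama, Total curvatures and minimal areas of complete open surfaces, Proc. Amer. Math. Soc. 94 (1985).
\bibitem[Wa]{Wa} R. Walter, A generalized Allendoerfer-Weil formula and an inequality of the Cohn-Vossen type, J. Differential Geom. 10 (1975).
\bibitem[Xu]{Xu} G. Xu, Integral of scalar curvature: sharp asymptotic bounds and rigidity, arXiv:2609.26357.
\bibitem[Ya]{Ya} S.-T. Yau, Problem section, in Seminar on Differential Geometry, Ann. of Math. Stud. 102 (1982).
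\end{thebibliography}

\end{document}
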